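\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[all]{xy}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{construction}[subsection]{Construction}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\THH}{THH}
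\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Tri}{\mathrm{Tri}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ho}{\mathrm{h}}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
\newcommand{\TClog}{\TC^{\mathrm{log}}}
\newcommand{\tri}{\triangle}
\newcommand{\ovl}{\overline}

\title[Logarithmic $\TC$ and triangulated categories]{Logarithmic topological cyclic homology\\ and the $K$-theory of triangulated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
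We prove an analog of the Dundas--Goodwillie--McCarthy theorem for ring spectra that need not be connective, and more generally for all idempotent complete stable $\infty$-categories: the fiber of the trace map from algebraic $K$-theory to logarithmic topological cyclic homology is a functor of the triangulated homotopy category. As an application, we show that $K$-theory with finite coefficients prime to the characteristic is a functor of triangulated categories, and so is rational $K$-theory in positive characteristic. Schlichting proved that this is false for integral $K$-theory.
\end{abstract}

\keywords{Logarithmic topological cyclic homology, cyclotomic trace, triangulated category, periodic ring spectrum}
\subjclass[2020]{19D55; 18G80, 19D10, 55P43}
\maketitle

\section{Introduction}
Topological cyclic homology computes the algebraic $K$-theory of a connective ring spectrum $A$ up to an algebraic error term. By the theorem of Dundas, Goodwillie and McCarthy~\cite{DGM13}, the fiber of the trace map $K(A)\to\TC(A)$ depends only on the ring $\pi_0A$. For periodic ring spectra $\TC$ is a poor approximation, and \emph{logarithmic} topological cyclic homology (log $\TC$) is meant to take its place. The basic example is the map of cofiber sequences
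\begin{equation}\label{eq:intro}
\xymatrix@-1pc{
K(\bZ)\ar[r]\ar[d] & K(ku)\ar[r]\ar[d] & K(KU)\ar[d]\\
\TC(\bZ)\ar[r] & \TC(ku)\ar[r] & \TClog(KU)
}
\end{equation}
of Blumberg and Mandell~\cite{BM08,BM20}, which is modeled on the work of Hesselholt and Madsen on local fields~\cite{HM03}. Rognes, Sagave and Schlichtkrull obtained a sequence of this kind for $\THH$ from log structures on ring spectra and computed its $V(1)$-homotopy~\cite{RSS15,RSS18}. Lundemo showed that the two approaches agree~\cite{Lun25}. The fiber of the right hand map in~\eqref{eq:intro} is again algebraic. However, this rests on a regularity property of $ku$. The analogous $K$-theory sequence for the Johnson--Wilson spectrum $E(n)$ is not a cofiber sequence when $n\geq2$~\cite{ABG18}.

We show here that the error term of log $\TC$ is always algebraic, with no hypothesis of connectivity, regularity or commutativity. The role of the ring $\pi_0A$ is taken over by the triangulated category of perfect $A$-modules. Consequently, log $\TC$ accounts for all of the dependence of $K$-theory on the choice of a model for a triangulated category.

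\subsection{Definition of log \texorpdfstring{$\TC$}{TC}}
Let $\cC$ be a small stable $\infty$-category, and let $K(\cC)$ be its connective $K$-theory spectrum. Each term $S_n\cC$ of Waldhausen's construction is in particular an additive $\infty$-category. As such it is a \emph{connective} ring spectrum with several objects, whose mapping spectra are the connective covers of the stable ones. Writing $\TC^{\oplus}$ for the integral topological cyclic homology of additive $\infty$-categories, we set
\[
\TClog(\cC)=\Sigma^{-1}|\TC^{\oplus}(S_\bullet\cC)|.
\]
There is a natural trace map $K(\cC)\to\TClog(\cC)$; see Sections~\ref{sec:additive} and~\ref{sec:logTC}. This definition is not ours. It is the one used by Dundas and McCarthy for exact categories~\cite{DM96}, in the form with connective mapping spectra introduced in~\cite{BM20}.

For a ring spectrum $A$ we write $\TClog(A)=\TClog(\Perf(A))$. This is $\TC(A)$ if $A$ is connective. For $KU$ and the periodic Adams summand it is the logarithmic theory discussed above (Proposition~\ref{prop:periodic}).

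\subsection{The fiber of the trace map}
Let $\Tri$ be the $(2,1)$-category of small idempotent complete triangulated categories, exact functors, and isomorphisms of exact functors. Neither its objects nor its morphisms are required to come from $\infty$-categories. We write $\ho\cC$ for the homotopy category of $\cC$.

\begin{theorem}\label{thm:main}
There are functors $K^{\tri},\TC^{\tri}\colon\Tri\to\Sp$ and a natural transformation $K^{\tri}\to\TC^{\tri}$ such that for every small idempotent complete stable $\infty$-category $\cC$ there is a natural cartesian square
\[
\xymatrix@-1pc{
K(\cC)\ar[r]\ar[d] & K^{\tri}(\ho\cC)\ar[d]\\
\TClog(\cC)\ar[r] & \TC^{\tri}(\ho\cC).
}
\]
In particular, the fiber of $K(\cC)\to\TClog(\cC)$ is a functor of the triangulated category $\ho\cC$.
\end{theorem}

The proof has the following outline. Applying the theorem of~\cite{DGM13} in each simplicial degree shows that the fiber depends only on the simplicial category $\ho S_\bullet\cC$. This is not enough, since an exact functor of triangulated categories does not come with an action on $\ho S_\bullet\cC$, and no axiom requires it to preserve the octahedra arising from $S_3\cC$. We therefore express the fiber in terms of the abelian category $\cA$ of finitely presented functors on $\ho\cC$. In the resulting formula, $\cC$ enters only through a natural transformation of degree three between two functors $\cA\to D^b(\cA)$. Its components are the extension classes by which Heller~\cite{Hel68} described triangulations. Finally, we show that the coherence data of a natural transformation are invisible to nil-invariant functors, so that the components suffice.

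\subsection{\texorpdfstring{$K$}{K}-theory of triangulated categories}
Whether higher $K$-theory can be defined on triangulated categories is an old question; see Neeman's survey~\cite{Nee05}. Neeman's constructions recover the $K$-theory of the heart of a bounded t-structure. In the other direction, Schlichting~\cite{Sch02} showed for odd $p$ that the stable module categories of $\bZ/p^2$ and $\bF_p[\epsilon]/\epsilon^2$ are equivalent as triangulated categories but have different $K$-groups. Muro and Raptis used this example to refute a conjecture about the $K$-theory of derivators~\cite{MR11}. Our second theorem shows that such examples disappear away from the characteristic.

\begin{theorem}\label{thm:coeff}
Let $\cC$ be a small idempotent complete stable $\infty$-category.
\begin{enumerate}[(i)]
\item If the integer $m$ acts invertibly on $\ho\cC$, then $K(\cC)/m\to K^{\tri}(\ho\cC)/m$ is an equivalence.
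\item If every identity morphism of $\ho\cC$ is annihilated by a power of the prime $p$, then $K(\cC)[1/p]\to K^{\tri}(\ho\cC)[1/p]$ is an equivalence.
\end{enumerate}
\end{theorem}

So with these coefficients, any two models of a triangulated category have the same $K$-theory, and every exact functor $\ho\cC\to\ho\cC'$ induces a map of $K$-theory spectra, compatibly with composition. For example, an exact functor between the derived categories of two smooth projective varieties over a field of characteristic zero acts on $K_*(-;\bZ/m)$ for every $m$, although it need not have a Fourier--Mukai kernel~\cite{RVN19}.

\subsection{Ring spectra with regular coefficients}
When the homotopy groups of a ring spectrum form a regular ring, the triangulated category can be replaced by this ring. For a graded ring $\Lambda$, let $K^{\gr}(\Lambda)$ and $\TC^{\gr}(\Lambda)$ be the $K$-theory and the topological cyclic homology of the additive category of finitely generated projective graded $\Lambda$-modules. Let $T$ denote the shift of the grading.

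\begin{theorem}\label{thm:regular}
Let $A$ be an associative ring spectrum such that $\pi_*A$ is graded coherent and every finitely presented graded $\pi_*A$-module has finite projective dimension. Then there is a cartesian square
\[
\xymatrix@-1pc{
K(A)\ar[r]\ar[d] & K^{\gr}(\pi_*A)/(1+T)\ar[d]\\
\TClog(A)\ar[r] & \TC^{\gr}(\pi_*A)/(1+T).
}
\]
\end{theorem}

This applies to the Johnson--Wilson, Lubin--Tate and Morava $K$-theory spectra of all heights. In general the graded ring $\pi_*A$ does not determine the fiber of the trace map, and ordinary $\TC$ cannot be used in place of log $\TC$ (Remark~\ref{rem:sharp}).

\subsection{Organization}
Section~\ref{sec:additive} collects the cited results and isolates the two properties of the fiber of the trace map that we use. In Section~\ref{sec:logTC} we define log $\TC$ and establish its basic properties, and in Section~\ref{sec:resolving} we resolve a stable $\infty$-category by an additive and an abelian one. Section~\ref{sec:triangulated} contains the construction of $K^{\tri}$ and $\TC^{\tri}$. Theorems~\ref{thm:main} and~\ref{thm:coeff} are proved in Section~\ref{sec:comparison}, and Theorem~\ref{thm:regular} in Section~\ref{sec:rings}.

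\section{Invariants of additive \texorpdfstring{$\infty$}{infinity}-categories}\label{sec:additive}
We write $\hom$ for mapping spectra and $X[i]$ for suspensions in a stable $\infty$-category. The categories to which we apply invariants are small with respect to a fixed universe.

\subsection{Stable envelopes}\label{subsec:envelope}
Let $\cP$ be an additive $\infty$-category. Its mapping spaces underlie connective spectra, and these define an embedding of $\cP$ into the $\infty$-category $\Fun^{\oplus}(\cP^{\op},\Sp)$ of additive functors. The \emph{stable envelope} $\St(\cP)$ is the closure of $\cP$ under finite limits and colimits. We use the following facts from~\cite{Bon10,Sos19}.

Additive functors from $\cP$ to a stable $\infty$-category $\cD$ extend uniquely to exact functors on $\St(\cP)$. The extension is an equivalence if $\cP$ is a full subcategory that generates $\cD$ under finite limits and colimits and $\hom_{\cD}(P,Q)$ is connective for $P,Q\in\cP$. If $\cP$ is an ordinary category, then $\St(\cP)$ is the $\infty$-category of bounded complexes in $\cP$. If $\cP$ is idempotent complete, then so is $\St(\cP)$, and $\cP$ is the heart of a bounded weight structure. In particular:
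\begin{enumerate}
\item[(W1)] Every object of $\St(\cP)$ has a finite filtration with $i$-th quotient in $\cP[i]$.
\item[(W2)] An object that has such a filtration concentrated in degrees $\leq i$, and another one concentrated in degrees $\geq i$, lies in $\cP[i]$.
\end{enumerate}

\subsection{\texorpdfstring{$K$}{K}-theory and the trace map}
By an \emph{exact category} we mean a full additive subcategory $\cE$ of a stable $\infty$-category that is closed under extensions. Exact functors are the additive functors preserving those cofiber sequences whose three terms lie in $\cE$. Examples are stable $\infty$-categories, abelian categories $\cA\subset D^b(\cA)$, and additive $\infty$-categories $\cP\subset\St(\cP)$ with their split exact structure. We write $K^{\oplus}(\cP)$ for the group completion of the space of objects of $\cP$ under direct sum. The results about connective $K$-theory and integral $\TC$ that we need are these.
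\begin{enumerate}
\item[(K1)] The map $K^{\oplus}(\cP)\to K(\St(\cP))$ is an equivalence \cite[\S1.7]{Wal85}, \cite{HS21}.
\item[(K2)] For an exact category $\cE$, the outer terms of a cofiber sequence define an equivalence $K(S_2\cE)\to K(\cE)\oplus K(\cE)$ \cite{Wal85,Bar16}.
\item[(K3)] If $\cK$ is a thick subcategory of a stable $\infty$-category $\cD$ and $\cD/\cK$ is the Verdier quotient, not idempotent completed, then $K(\cK)\to K(\cD)\to K(\cD/\cK)$ is a cofiber sequence \cite{Wal85,HLS24}.
\item[(K4)] If $\cD$ has a bounded t-structure, then $K(\cD^{\heartsuit})\to K(\cD)$ is an equivalence~\cite{Bar15}.
\item[(T1)] The functor $\TC$ on stable $\infty$-categories inverts idempotent completions, takes the sequences in (K3) to cofiber sequences, and receives a natural trace map from $K$ \cite{BM12,BGT13,NS18}.
\item[(T2)] A map of connective ring spectra that is surjective on $\pi_0$ with nilpotent kernel induces an equivalence on the fiber of $K\to\TC$ \cite[Theorem~7.0.0.2]{DGM13}.
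\end{enumerate}

\subsection{Admissible functors}
For an object $X$ of an additive $\infty$-category $\cP$, let $\add(X)\subset\cP$ consist of the objects that are retracts of finite sums of copies of $X$. These subcategories form a filtered poset. We call $\cP$ \emph{monogenic} if it is one of them.

\begin{definition}
A functor $E$ from additive $\infty$-categories to spectra is \emph{admissible} if it preserves finite products and $\colim E(\add(X))\to E(\cP)$ is an equivalence for every $\cP$.
\end{definition}

A functor from a monogenic category to $\cP$ factors through a smallest $\add(X)$. So the second condition says that $E$ is left Kan extended from monogenic categories. The functor $K^{\oplus}$ is admissible. We let $\TC^{\oplus}$ be the admissible functor given by $\TC\circ\St$ on monogenic categories. Thus $\TC^{\oplus}(\cP)$ is the filtered colimit of the spectra $\TC(\End(X))$, where $\End(X)$ is the connective endomorphism ring spectrum. We set
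\[
\Kinf=\fib(K^{\oplus}\to\TC^{\oplus}).
\]

\begin{lemma}\label{lem:generators}
The admissible functors are generated under colimits and desuspensions by the functors $E_{\cR}=K^{\oplus}(\Fun^{\oplus}(\cR,-))$ with $\cR$ monogenic.
\end{lemma}
\begin{proof}
Restriction identifies admissible functors with product preserving functors on the semiadditive $\infty$-category of monogenic categories. The functor $E_{\cR}$ is admissible, and it is the group completion of the functor corepresented by $\cR$. Hence $\hom(E_{\cR},E)\simeq E(\cR)$ by the Yoneda lemma, and the $E_{\cR}$ are compact generators.
\end{proof}

\begin{definition}\label{def:infinitesimal}
Let $f\colon\cP\to\cQ$ be an additive functor such that $\ho f$ is full and essentially surjective. Let $\cP_0\subset\cP$ consist of the objects that $f$ sends to zero.
\begin{enumerate}[(i)]
\item We call $f$ a \emph{nilpotent extension} if the morphisms annihilated by $\ho f$ form a nilpotent ideal of $\ho\cP$.
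\item We call $f$ a \emph{finite quotient} if $\cP_0$ is idempotent complete and every $X\in\cP$ admits a map $P_X\to X$ with $P_X\in\cP_0$ through which every morphism into $X$ annihilated by $\ho f$ factors.
\end{enumerate}
An admissible functor $E$ is \emph{infinitesimal} if it takes nilpotent extensions to equivalences and $E(\cP_0)\to E(\cP)\to E(\cQ)$ is a cofiber sequence for every finite quotient.
\end{definition}

The next statement is a variant for connective $K$-theory of results of Elmanto and Sosnilo~\cite{ES22}. An additive $\infty$-category is \emph{$p$-power torsion} if it satisfies the hypothesis of Theorem~\ref{thm:coeff}(ii).

\begin{proposition}\label{prop:infinitesimal}
The functor $\Kinf$ is infinitesimal. The functor $K^{\oplus}[1/p]$ satisfies the same conditions on $p$-power torsion categories.
\end{proposition}
\begin{proof}
Let $f$ be a nilpotent extension. If $fY$ is a retract of $fX^n$, then lifting the two maps exhibits $Y$ as a retract of $X^n$. So $\add(X)\to\add(fX)$ is again a nilpotent extension, and it suffices to treat this functor. By cofinality, $K^{\oplus}(\add(X))$ is obtained from $K(\End(X))$ by restricting $\pi_0$ to the subgroup generated by the objects of $\add(X)$. These subgroups correspond under $K_0(\End(X))\cong K_0(\End(fX))$. Hence $\Kinf(f)$ is an equivalence by (T2). For $K^{\oplus}[1/p]$ we use instead that $K[1/p]$ inverts the ring maps in (T2) when $p$ is nilpotent. This is due to Waldhausen for the maps $R\to\pi_0R$ \cite{Wal78} and to Weibel for discrete rings~\cite{Wei81}.

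Now let $f$ be a finite quotient. Consider pairs $\add(P)\subset\add(Y)$, where $Y=X\oplus P$ and $P\in\cP_0$ has $P_X$ as a summand. They form a filtered poset and exhaust $\cP_0\subset\cP$. Since $\add(P)$ is idempotent complete, $\St(\add(P))$ is thick in $\St(\add(Y))$. In the Verdier quotient, the mapping spectrum between $U,V\in\add(Y)$ is the cofiber of
\[
\hom(P,V)\otimes_{\End(P)}\hom(U,P)\to\hom(U,V).
\]
It is connective. Its $\pi_0$ is $\ho\cP(U,V)$ modulo the maps factoring through $\add(P)$, which is $\ho\cQ(fU,fV)$ by the choice of $P$. So the Verdier quotient is the stable envelope of an additive $\infty$-category that maps to the full subcategory $f(\add(Y))\subset\cQ$ by an equivalence on homotopy categories. By (K1), (K3), (T1) and the first part,
\[
\Kinf(\add(P))\to\Kinf(\add(Y))\to\Kinf(f(\add(Y)))
\]
is a cofiber sequence. Both $K^{\oplus}$ and $\TC^{\oplus}$ preserve filtered unions of full additive subcategories, so we can pass to the colimit. The same argument applies to $K^{\oplus}[1/p]$.
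\end{proof}

\section{Logarithmic topological cyclic homology}\label{sec:logTC}
Let $\cE$ be an exact category. An object $X$ of $S_n\cE$ is a diagram of objects $X_{ij}\in\cE$ for $0\leq i\leq j\leq n$, with $X_{ii}=0$, in which all $X_{ij}\to X_{ik}\to X_{jk}$ are cofiber sequences. It is determined by the string $X_{01}\to\dots\to X_{0n}$. For $Y\in\cE$ and $1\leq i\leq n$, we write $L_iY$ for the string that is zero before position $i$ and constant with value $Y$ from there on. The functor $L_i$ is left adjoint to $X\mapsto X_{0i}$ and right adjoint to $X\mapsto X_{i-1,n}$. Every $X$ is an iterated extension of the $n$ objects $L_i(X_{i-1,i})$.

\begin{definition}
For an admissible functor $E$ and an exact category $\cE$, we let
\[
E^S(\cE)=\Sigma^{-1}|E(S_\bullet\cE)|.
\]
The \emph{logarithmic topological cyclic homology} of $\cE$ is $\TClog(\cE)=(\TC^{\oplus})^S(\cE)$.
\end{definition}

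The $1$-skeleton provides a map $E(\cE)\to E^S(\cE)$. Group completion commutes with realization, and the realization of the spaces of objects of $S_\bullet\cE$ is connected. Hence $(K^{\oplus})^S=K$, and we get a natural fiber sequence
\[
(\Kinf)^S(\cE)\to K(\cE)\to\TClog(\cE).
\]
Since $\TC/p$ commutes with colimits of connective cyclotomic spectra~\cite{CMM21}, the $p$-completion of $\TClog(\cE)$ is the $p$-adic $\TC$ of the cyclotomic spectrum obtained by applying the same construction to $\THH$.

For $\THH$, results like the next two propositions appear in~\cite{DM96,Dun98,BM20}. The first one holds for all admissible functors.

\beg{proposition}\label{prop:universal}
Let $E$ be admissible.
\begin{enumerate}[(i)]
\item The map $E^S(S_2\cE)\to E^S(\cE)\oplus E^S(\cE)$ is an equivalence. Hence $E^S(g)\simeq E^S(g')+E^S(g'')$ for every cofiber sequence $g'\to g\to g''$ of exact functors.
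\item If $\cD$ has a bounded t-structure, then $E^S(\cD^{\heartsuit})\to E^S(\cD)$ is an equivalence.
\item Let $q\colon\cD\to\cC$ be an exact functor of stable $\infty$-categories. Suppose that $\cD$ is an increasing union of full additive subcategories $\cD_k$, closed under retracts, such that each $q|\cD_k$ has a fully faithful right adjoint. Then $E^S(\ker q)\to E^S(\cD)\to E^S(\cC)$ is a cofiber sequence.
\end{enumerate}
\end{proposition}
\begin{proof}
The construction $E\mapsto E^S(\cE)$ preserves colimits, so by Lemma~\ref{lem:generators} we may assume that $E=E_{\cR}$. Then
\[
E^S(\cE)\simeq K(\Fun^{\oplus}(\cR,\cE)),
\]
where the functor category has the pointwise exact structure. Now (i) follows from (K2). In (ii), the pointwise t-structure on $\Fun^{\oplus}(\cR,\cD)$ is bounded because $\cR$ is monogenic. Its heart is $\Fun^{\oplus}(\cR,\cD^{\heartsuit})$, so (K4) applies.

In (iii), the functor $\Fun^{\oplus}(\cR,\cD_k)\to\Fun^{\oplus}(\cR,\cC)$ has a fully faithful right adjoint and is therefore the localization at the maps it inverts. Since $\cR$ is monogenic, $\Fun^{\oplus}(\cR,\cD)$ is the union of the $\Fun^{\oplus}(\cR,\cD_k)$. Localization commutes with filtered colimits, so $\Fun^{\oplus}(\cR,\cC)$ is the Verdier quotient of $\Fun^{\oplus}(\cR,\cD)$ by $\Fun^{\oplus}(\cR,\ker q)$. The claim follows from (K3).
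\end{proof}

\begin{proposition}\label{prop:sphere}
Let $\cP$ be an idempotent complete additive $\infty$-category. Then $E(\cP)\to E^S(\St(\cP))$ is an equivalence if $E$ is infinitesimal, and also if $E$ is $K^{\oplus}$ or $\TC^{\oplus}$.
\end{proposition}

In particular, $\TClog(A)\simeq\TC(A)$ for a connective ring spectrum $A$. The proof uses the following category of filtered objects. A \emph{tower} is a functor $X\colon(\bZ,\leq)\to\St(\cP)$ that vanishes for $i\ll0$, is constant with value $X_\infty$ for $i\gg0$, and has $\gr_iX=X_i/X_{i-1}$ in $\cP[i]$. The towers form an idempotent complete exact category $\cE(\cP)$. Let $\cE_0(\cP)$ consist of the towers with $X_\infty=0$. By (W2), these are precisely the finitely supported functors with $X_i\in\cP[i]$ for all $i$.

\begin{lemma}\label{lem:towers}
The functor $\cE(\cP)\to\St(\cP)$ sending $X$ to $X_\infty$ is a finite quotient.
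\end{lemma}
\begin{proof}
It is essentially surjective by (W1). For a tower $Y$, define $Y(k)_i=Y_{i+k}$. The cofiber of $\hom(X,Y(k-1))\to\hom(X,Y(k))$ is
\[
\textstyle\prod_i\hom(\gr_iX,\gr_{i+k}Y),
\]
which is $k$-connective, and $\hom(X,Y(k))\simeq\hom(X_\infty,Y_\infty)$ for $k\gg0$. So
\[
\pi_0\hom(X,Y)\to\pi_0\hom(X,Y(1))\cong\pi_0\hom(X_\infty,Y_\infty)
\]
is surjective, and every element of its kernel factors through $P_Y=\fib(Y\to Y(1))$. We have $(P_Y)_i=(\gr_{i+1}Y)[-1]\in\cP[i]$, so $P_Y$ lies in $\cE_0(\cP)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
Let $E$ be infinitesimal. The functor $S_n\cP\to\cP^n$ given by the entries $X_{i-1,i}$ is a nilpotent extension. Hence $E(S_\bullet\cP)$ is the bar construction on $E(\cP)$, and $E(\cP)\to E^S(\cP)$ is an equivalence.

The objects $L_iP$ with $P\in\cP$ generate $S_n\St(\cP)$, and the mapping spectra between them are connective. So $S_n\St(\cP)\simeq\St(S_n\cP)$, and under this equivalence $S_n\cE(\cP)$ corresponds to $\cE(S_n\cP)$. Applying Lemma~\ref{lem:towers} to each $S_n\cP$ and realizing, we obtain a cofiber sequence
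\begin{equation}\label{eq:towers}
E^S(\cE_0(\cP))\to E^S(\cE(\cP))\to E^S(\St(\cP)).
\end{equation}

A tower $X$ is naturally filtered by the towers $j\mapsto X_{\min(i,j)}$. The $i$-th quotient is zero below $i$ and constant with value $\gr_iX$ from there on. We apply Proposition~\ref{prop:universal}(i) to the towers with $\gr_iX=0$ for $|i|>a$ and let $a$ tend to infinity. This shows that the functors $X\mapsto(\gr_iX)[-i]$ identify $E^S(\cE(\cP))$ with $\bigoplus_{\bZ}E^S(\cP)$.

Likewise, an object $X$ of $\cE_0(\cP)$ is naturally filtered by the towers obtained by replacing $X_j$ with $0$ for $j<i$. Hence the functors $X\mapsto X_i[-i]$ identify $E^S(\cE_0(\cP))$ with $\bigoplus_{\bZ}E^S(\cP)$. The tower whose only nonzero term is $X_i=P[i]$ has $\gr_iX=P[i]$ and $\gr_{i+1}X=P[i+1]$. So the first map in~\eqref{eq:towers} sends the $i$-th summand diagonally to the summands $i$ and $i+1$. The zeroth summand therefore maps to the cofiber by an equivalence, as claimed.

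For $K^{\oplus}$ the statement is (K1). For $\TC^{\oplus}$ it follows from the cases of $K^{\oplus}$ and $\Kinf$.
\end{proof}

\subsection{Frobenius categories}
Log $\TC$ does not take all Verdier quotients to cofiber sequences, as~\eqref{eq:intro} shows. We need one more case in which it does. Let $\cA$ be an abelian category that has enough projectives and enough injectives, and in which these coincide. Let $\cT\subset\cA$ be the subcategory of projectives, and set
\begin{equation}\label{eq:KDS}
\cK=\St(\cT),\qquad \cD=D^b(\cA),\qquad \cS=\cD/\cK.
\end{equation}
The functor $\cA\to\cS$ identifies $\ho\cS$ with the stable category of $\cA$, that is, the quotient of $\cA$ by the maps that factor through a projective~\cite{KV87,Ric89}.

\begin{proposition}\label{prop:frobenius}
If $E$ is infinitesimal, then $E^S(\cK)\to E^S(\cD)\to E^S(\cS)$ is a cofiber sequence.
\end{proposition}
\begin{proof}
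By Propositions~\ref{prop:universal}(ii) and~\ref{prop:sphere} we may replace $\cK$ by $\cT$ and $\cD$ by $\cA$. The objects annihilated by $S_n\cA\to S_n\cS$ are those of $S_n\cT$, so it suffices to show that this functor is a finite quotient.

Give $S_n\cA$ the entrywise exact structure. For $P\in\cT$ the object $L_iP$ is projective and injective, because both adjoints of $L_i$ are exact. Every object is an iterated extension of objects $L_iF$. So $S_n\cA$ is a Frobenius exact category with projectives $S_n\cT$, and we get an exact functor of triangulated categories from its stable category to $\ho S_n\cS$. In both, the morphisms from $L_iF$ to $X$ are given by $\ho\cS(F,X_{0i})$, and both are generated by the objects $L_iF$. Hence this functor is an equivalence. We may now take for $P_X\to X$ any admissible epimorphism from a projective.
\end{proof}

\section{Resolving subcategories}\label{sec:resolving}
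Let $\cC$ be an idempotent complete stable $\infty$-category, and let $\cP\subset\cC$ be a full additive subcategory that is closed under retracts. The inclusion extends to an exact functor $q\colon\St(\cP)\to\cC$. For $X\in\cC$ we write $\underline{X}$ for the restriction of $\hom(-,X)$ to $\cP$, and we set
\[
yX=\tau_{\geq0}\underline{X},\qquad h_X=\pi_0\underline{X}.
\]
Truncations and boundedness refer to the pointwise t-structure on $\Fun^{\oplus}(\cP^{\op},\Sp)$. On $\cP$, the functor $y$ is the embedding into $\St(\cP)$.

\begin{definition}\label{def:resolving}
The subcategory $\cP$ is \emph{resolving} if
\begin{enumerate}[(a)]
\item $\cP[d]=\cP$ for some $d>0$, and $\underline{X}=0$ only for $X=0$;
\item $yX$ lies in $\St(\cP)$ for every $X\in\cC$.
\end{enumerate}
\end{definition}

The main example is $\cP=\cC$. For $K$-theory, the sequence in the next proposition is known. It generalizes those of~\cite{BM08,BL14}, and versions of it appear in~\cite{LMMT24,RSW24}.

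\begin{proposition}\label{prop:resolving}
Let $\cP$ be resolving, and let $\cA$ be the category of finitely presented additive functors from $\ho\cP^{\op}$ to abelian groups. Then $\cA$ is the heart of a bounded t-structure on $\ker q$, and for every admissible $E$ there is a cofiber sequence
\[
E^S(\cA)\to E^S(\St(\cP))\to E^S(\cC).
\]
If $X\to Y\to Z$ is a cofiber sequence in $\cC$ with $Y,Z\in\cP$, then the object $\cok(h_Y\to h_Z)$ of $\cA$ is the total cofiber of $yX\to yY\to yZ$.
\end{proposition}
\begin{proof}
The fiber of $yY\to yZ$ has connective cover $yX$, and its only negative homotopy group is $F=\cok(h_Y\to h_Z)$ in degree $-1$. This gives the last statement, and by (b) it shows that $\cA\subset\St(\cP)$. The functor $h_X$ is finitely presented, being $\pi_0$ of a connective compact object, and it surjects onto $\ker(h_Y\to h_Z)$. So $\ho\cP$ has weak kernels. Hence $\cA$ is closed under kernels, cokernels and extensions in the category of all additive functors. Since $\pi_iyP=h_{P[-i]}$ for $i\geq0$, it follows that all homotopy groups of objects of $\St(\cP)$ lie in $\cA$.

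For $D\in\St(\cP)$ we have $\hom(D,\underline{X})\simeq\hom(qD,X)$, the object $D$ is bounded below, and the fiber of $D\to\underline{qD}$ is bounded above. Indeed, these statements hold for $D=yP$ and are preserved by finite limits and colimits. By (a), an object $\underline{X}$ is bounded above only if $X=0$. So $qD=0$ if and only if $D$ is bounded. Thus $\ker q$ consists of all bounded functors with homotopy groups in $\cA$, which gives the t-structure.

The composite $yX\to\underline{qyX}\to\underline{X}$ and its first map have bounded above fibers. So $qyX\to X$ is an equivalence, again by (a). It follows that the restriction of $q$ to the $(-k)$-connective objects has the fully faithful right adjoint $X\mapsto y(X[k])[-k]$. Parts (ii) and (iii) of Proposition~\ref{prop:universal} now provide the cofiber sequence.
\end{proof}

\section{Invariants of triangulated categories}\label{sec:triangulated}
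In this section we attach to each admissible functor $E$ a functor $E^{\tri}\colon\Tri\to\Sp$.

\subsection{Morphisms of higher triangles}
Let $\cD$ be a stable $\infty$-category. We define an ordinary additive category $\ovl{S}_n\cD$ with the same objects as $S_n\cD$. A morphism $X\to Y$ is a family of maps $f_{ij}\colon X_{ij}\to Y_{ij}$ in $\ho\cD$ that gives a morphism of triangles
\[
\xymatrix@-1pc{
X_{ij}\ar[r]\ar[d] & X_{ik}\ar[r]\ar[d] & X_{jk}\ar[r]\ar[d] & X_{ij}[1]\ar[d]\\
Y_{ij}\ar[r] & Y_{ik}\ar[r] & Y_{jk}\ar[r] & Y_{ij}[1]
}
\]
for all $i\leq j\leq k$. These are the usual morphisms of higher triangles; compare~\cite{Kun07}. We obtain a simplicial additive category and a map $S_\bullet\cD\to\ovl{S}_\bullet\cD$, naturally in $\cD$. We set
\[
\ovl{E}(\cD)=\Sigma^{-1}|E(\ovl{S}_\bullet\cD)|.
\]

\begin{lemma}\label{lem:triangles}
If $E$ is infinitesimal, then $E^S(\cD)\to\ovl{E}(\cD)$ is an equivalence.
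\end{lemma}
\begin{proof}
The functor $\ho S_n\cD\to\ovl{S}_n\cD$ need not be full. We therefore compare both sides with the category $\cQ$ of strings $X_{01}\to\dots\to X_{0n}$ in $\ho\cD$, and show that both $S_n\cD\to\cQ$ and $\ovl{S}_n\cD\to\cQ$ are nilpotent extensions.

Strings are indexed by a free category. So every object and every morphism of $\cQ$ lifts to $S_n\cD$, and hence to $\ovl{S}_n\cD$. A morphism of $\ho S_n\cD$ that vanishes in $\cQ$ annihilates all maps out of the objects $L_iY$. Since every object is an iterated extension of $n$ of these, a composite of $n$ such morphisms is zero.

Now let $f\colon X\to Y$ and $g\colon Y\to Z$ be morphisms of $\ovl{S}_n\cD$ that vanish in $\cQ$. The composite of $f_{ij}$ with $Y_{ij}\to Y_{0i}[1]$ is zero, so $f_{ij}$ factors through $Y_{0j}\to Y_{ij}$. The composite of the latter map with $g_{ij}$ is zero. Hence $gf=0$.
\end{proof}

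\subsection{The Heller transformation}
Let $\cT$ be an object of $\Tri$ with suspension $\Sigma$. Let $\cA$ be the category of finitely presented functors on $\cT^{\op}$, and write $h_X=\cT(-,X)$. By a theorem of Freyd~\cite{Fre66}, the category $\cA$ is abelian with enough projectives and injectives, and both classes consist of the functors $h_X$. So we can form $\cK$, $\cD$ and $\cS$ as in~\eqref{eq:KDS}. These stable $\infty$-categories depend only on the additive category $\cT$, and they exist whether or not $\cT$ has a model.

Let $T\colon\cA\to\cA$ be the exact functor $TF=F\circ\Sigma$. Given $F\in\cA$, we choose a distinguished triangle $X\to Y\to Z\xrightarrow{w}\Sigma X$ with $F\cong\cok(h_Y\to h_Z)$. Then $w$ identifies $F$ with $\ker(h_{\Sigma X}\to h_{\Sigma Y})$, and we obtain an exact sequence
\begin{equation}\label{eq:heller}
0\to TF\to h_X\to h_Y\to h_Z\to F\to0.
\end{equation}
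Let $C$ be the complex $h_X\to h_Y\to h_Z$ in degrees $2,1,0$. We define $\theta_F$ by the Postnikov triangle
\[
C\to F\xrightarrow{\theta_F}TF[3]
\]
in $\ho\cD$. Up to a universal sign, $\theta_F$ is the Yoneda class of~\eqref{eq:heller}. The next lemma is due to Heller~\cite[\S16]{Hel68}.

\begin{lemma}\label{lem:heller}
The map $\theta_F$ is independent of the choices and natural in $F$. For a short exact sequence $F'\to F''\to F$ in $\cA$, the maps $\theta$ form a morphism from the associated triangle to its image under the exact functor $T[3]$.
\end{lemma}
\begin{proof}
A map $f\colon F\to G$ lifts to any chosen presentations by projectivity, and then to a map of distinguished triangles. The resulting map of the sequences~\eqref{eq:heller} is $Tf$ on the left and $f$ on the right. This proves the first claim.

Let $\partial\colon F\to F'[1]$ be the connecting map. The image of the triangle under $T[3]$ has connecting map $-(T\partial)[3]$, so we must show that
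\[
\theta_{F'}[1]\circ\partial=-(T\partial)[3]\circ\theta_F.
\]
By naturality we may assume that $F''=h_Z$, so that $F'=\cok(h_X\to h_Y)$. We compute $\theta_{F'}$ from the rotated triangle $\Sigma^{-1}Z\to X\to Y\to Z$, whose first map is $-\Sigma^{-1}w$. The two Yoneda products are then represented by exact sequences
\[
0\to TF'\to h_{\Sigma^{-1}Z}\to h_X\to h_Y\to h_Z\to F\to0
\]
that differ only in the sign of the map $h_{\Sigma^{-1}Z}\to h_X$.
\end{proof}

\begin{construction}\label{constr:tri}
The inclusion $\cA\to\cD$ and the functor $T[3]$ induce two simplicial functors $S_\bullet\cA\to\ovl{S}_\bullet\cD$. By Lemma~\ref{lem:heller}, the maps $\theta_{F_{ij}}$ define a simplicial natural transformation between them. It becomes invertible in $\ovl{S}_\bullet\cS$, because the fiber of $\theta_F$ lies in $\cK$. So $\theta$ makes
\begin{equation}\label{eq:square}
\xymatrix@-1pc{
S_\bullet\cA\ar[rr]\ar[d]_{T[3]} && \ovl{S}_\bullet\cD\ar[d]\\
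\ovl{S}_\bullet\cD\ar[rr] && \ovl{S}_\bullet\cS
}
\end{equation}
a commutative square of simplicial objects in the $(2,1)$-category of additive categories. For admissible $E$, this square induces a map $\theta_*$ from $E^S(\cA)$ to the pullback below. Writing $\delta$ for the diagonal, we define
\[
E^{\tri}(\cT)=\cof\Bigl((\theta_*,\delta)\colon E^S(\cA)\oplus\ovl{E}(\cD)\to\ovl{E}(\cD)\times_{\ovl{E}(\cS)}\ovl{E}(\cD)\Bigr).
\]
We abbreviate $(K^{\oplus})^{\tri}$ to $K^{\tri}$ and $(\TC^{\oplus})^{\tri}$ to $\TC^{\tri}$.
\end{construction}

\begin{lemma}
The spectrum $E^{\tri}(\cT)$ is functorial in $\cT\in\Tri$, and it is functorial and exact in $E$.
\end{lemma}
\begin{proof}
An exact functor $G\colon\cT\to\cT'$ preserves weak kernels, so its right exact extension $G_!\colon\cA\to\cA'$ is exact. It preserves projectives, and the isomorphism $G\Sigma\cong\Sigma G$ induces $G_!T\cong TG_!$. Hence the four vertices and the four edges of~\eqref{eq:square} are pseudofunctorial in $\cT$. Since we work in a $(2,1)$-category, the only remaining condition is that $G_!$ takes $\theta_F$ to $\theta_{G_!F}$. This holds because $G_!$ takes~\eqref{eq:heller} to the sequence associated with the image of the triangle under $G$, which is distinguished. The statement about $E$ is immediate from the definition.
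\end{proof}

\section{The comparison with the homotopy category}\label{sec:comparison}
Let $\cC$ be an idempotent complete stable $\infty$-category. We apply the notation of the previous section to $\cT=\ho\cC$, and we write $\St(\cC)$ for the stable envelope of the underlying additive $\infty$-category of $\cC$. Proposition~\ref{prop:resolving} with $\cP=\cC$ gives an exact functor
\[
\Phi\colon\cA\to\St(\cC)\to\St(\ho\cC)=\cK\subset\cD,
\]
naturally in $\cC$. Its source and target depend only on $\cT$, but the functor itself is defined using $\cC$.

\begin{lemma}\label{lem:Phi}
There are isomorphisms $H_0\Phi(F)\cong F$ and $H_2\Phi(F)\cong TF$, natural in $F$ and in $\cC$, and the other homology objects of $\Phi(F)$ vanish. The resulting Postnikov cofiber sequence of exact functors $\cA\to\cD$,
\[
\Phi\to\id\xrightarrow{\ \Theta\ }T[3],
\]
satisfies $\Theta_F=\theta_F$ in $\ho\cD$ for every $F$.
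\end{lemma}
\begin{proof}
Choose a cofiber sequence $X\to Y\to Z$ in $\cC$ with $F\cong\cok(h_Y\to h_Z)$. The last statement of Proposition~\ref{prop:resolving} identifies $\Phi(F)$ with the complex $h_X\to h_Y\to h_Z$, naturally in the cofiber sequence. So~\eqref{eq:heller} provides the isomorphisms. Every map in $\cA$ is induced by a map between any chosen cofiber sequences, since a commutative square in $\ho\cC$ lifts to $\cC$. Hence the isomorphisms are independent of choices and natural in $F$. They are visibly preserved by exact functors of stable $\infty$-categories. There are no higher coherences to check because $\cA$ is an ordinary category. The last statement now holds by the definition of $\theta_F$.
\end{proof}

Let $\cW$ be the stable $\infty$-category of arrows $M\to N$ in $\cD$ whose fiber lies in $\cK$. These arrows become equivalences in $\cS$. So source and target define a map
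\begin{equation}\label{eq:W}
E^S(\cW)\to\ovl{E}(\cD)\times_{\ovl{E}(\cS)}\ovl{E}(\cD).
\end{equation}
We view $\Theta$ as an exact functor $\cA\to\cW$, and we let $\delta\colon\cD\to\cW$ send an object to its identity map.

\begin{lemma}\label{lem:W}
For admissible $E$ there is a cofiber sequence
\[
E^S(\cD)\xrightarrow{\delta}E^S(\cW)\xrightarrow{\fib}E^S(\cK).
\]
If $E$ is infinitesimal, then~\eqref{eq:W} is an equivalence.
\end{lemma}
\begin{proof}
An arrow $u\colon M\to N$ sits in a natural cofiber sequence $(\fib(u)\to0)\to u\to\id_N$. By Proposition~\ref{prop:universal}(i), the fiber and the target therefore define an equivalence $E^S(\cW)\simeq E^S(\cK)\oplus E^S(\cD)$. This proves the first claim.

For the second claim, we map the two sides of~\eqref{eq:W} to $E^S(\cD)$ and $\ovl{E}(\cD)$ by the target functor and the second projection. The induced map of fibers is the canonical map $E^S(\cK)\to\fib(\ovl{E}(\cD)\to\ovl{E}(\cS))$. It is an equivalence by Proposition~\ref{prop:frobenius} and Lemma~\ref{lem:triangles}. The map $E^S(\cD)\to\ovl{E}(\cD)$ is an equivalence by the same lemma.
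\end{proof}

\begin{theorem}\label{thm:comparison}
There is a map $E^S(\cC)\to E^{\tri}(\ho\cC)$ that is natural in $\cC$ and in the admissible functor $E$. It is an equivalence if $E$ is infinitesimal.
\end{theorem}
\begin{proof}
We define the map as the composite
\begin{align*}
E^S(\cC)&\simeq\cof\bigl(E^S(\cA)\to E^S(\St(\cC))\bigr)\\
&\to\cof\bigl(\Phi\colon E^S(\cA)\to E^S(\cK)\bigr)\\
&\simeq\cof\bigl((\Theta,\delta)\colon E^S(\cA)\oplus E^S(\cD)\to E^S(\cW)\bigr)\\
&\to E^{\tri}(\ho\cC).
\end{align*}
The first equivalence is Proposition~\ref{prop:resolving}. The second one follows from Lemma~\ref{lem:W}, since $\fib\circ\,\Theta\simeq\Phi$. The last map is induced by~\eqref{eq:W} and by $E^S(\cD)\to\ovl{E}(\cD)$. To define it, we must identify the composite of $E^S(\Theta)$ and~\eqref{eq:W} with $\theta_*$, naturally in $\cC$. Both maps arise by applying $E$ to a commutative square with the vertices and edges of~\eqref{eq:square}. A morphism in $\ovl{S}_n\cS$ is determined by its components in $\ho\cS$. So by Lemma~\ref{lem:Phi} the natural isomorphisms filling the two squares are \emph{equal}, which gives the identification.

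Let $E$ be infinitesimal. The functor $\cC\to\ho\cC$ is a nilpotent extension, so $E^S(\St(\cC))\to E^S(\cK)$ is an equivalence by Proposition~\ref{prop:sphere}. Hence the map in the second line is an equivalence. The map in the last line is an equivalence by Lemmas~\ref{lem:triangles} and~\ref{lem:W}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We obtain the square by applying Theorem~\ref{thm:comparison} to the trace map $K^{\oplus}\to\TC^{\oplus}$. Both $E^S$ and $E^{\tri}$ are exact in $E$, so the map of vertical fibers is $(\Kinf)^S(\cC)\to(\Kinf)^{\tri}(\ho\cC)$. It is an equivalence because $\Kinf$ is infinitesimal by Proposition~\ref{prop:infinitesimal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coeff}]
Each of the two hypotheses is inherited by all categories that we have built from $\cC$. In case (i), the integer $m$ acts invertibly on $\THH$, and hence on $\TC$, of their connective endomorphism rings. So $\TClog(\cC)/m$ and $\TC^{\tri}(\ho\cC)/m$ vanish, and the claim follows from Theorem~\ref{thm:main}.

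In case (ii), the proof of Theorem~\ref{thm:comparison} uses the conditions of Definition~\ref{def:infinitesimal} only for $p$-power torsion categories. By Proposition~\ref{prop:infinitesimal}, it therefore applies to $E=K^{\oplus}[1/p]$.
\end{proof}

\begin{remark}
The functors $K^{\tri}$ and $\TC^{\tri}$ are defined on triangulated categories without a model, but we do not claim a localization theorem in that generality. We have also not compared $K^{\tri}$ with Neeman's constructions, and our results say nothing about negative $K$-groups.
\end{remark}

\section{Logarithmic \texorpdfstring{$\TC$}{TC} of periodic ring spectra}\label{sec:rings}
We now apply Proposition~\ref{prop:resolving} to smaller resolving subcategories. Our first example recovers the localization sequences of~\cite{BM08,BM20,BL14}.

\begin{proposition}\label{prop:periodic}
Let $A$ be a ring spectrum with a unit of positive degree, and let $a$ be its connective cover. Suppose that $\pi_0A$ is regular noetherian and perfect as an $a$-module, and that each $\pi_iA$ is finitely generated over $\pi_0A$. Then there is a cofiber sequence
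\[
\TC(\pi_0A)\to\TC(a)\to\TClog(A)
\]
whose first map is the transfer. It is compatible under the trace map with the corresponding sequence in $K$-theory.
\end{proposition}
\begin{proof}
Let $\cP=\add(A)\subset\Perf(A)$, so that $\St(\cP)=\Perf(a)$. Finitely generated $\pi_0A$-modules are perfect over $a$. Hence the perfect $A$-modules $X$ for which all $\tau_{\geq k}X$ are perfect over $a$ form a thick subcategory. It contains $A$, so $\cP$ is resolving.

Restriction of scalars defines a t-exact functor $\Perf(\pi_0A)\to\ker q$ that is an equivalence on hearts. The sequence now follows from Propositions~\ref{prop:universal}(ii), \ref{prop:sphere} and~\ref{prop:resolving}. To identify its first map, we use the natural map $\TClog(\cD)\to\Sigma^{-1}|\TC(S_\bullet\cD)|\simeq\TC(\cD)$ for stable $\cD$. On $\Perf(a)$ and $\Perf(\pi_0A)$ it is inverse to the equivalence of Proposition~\ref{prop:sphere}.
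\end{proof}

The proposition applies to $KU$, $KO$, the periodic Adams summand $L$ and the Lubin--Tate spectra. For $KU$ and $L$, Lundemo identifies the cofiber of the transfer in $\THH$, as a cyclotomic spectrum, with the log $\THH$ of the connective cover for the log structure generated by the periodicity class~\cite[Theorem~D]{Lun25}. After $p$-completion, $\TClog(KU)$ and $\TClog(L)$ are therefore the topological cyclic homology of the log $\THH$ spectra computed in~\cite{RSS18}.

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Let $\cP\subset\Perf(A)$ consist of the retracts of finite sums of suspensions and desuspensions of $A$. Then $\ho\cP$ is the category of finitely generated projective graded $\pi_*A$-modules, and $\cA$ is the category of finitely presented ones. By coherence, $\pi_*X$ is finitely presented for every perfect module $X$. The functor $y$ preserves cofiber sequences that are short exact on homotopy groups. Realizing a finite projective resolution of $\pi_*X$ by such sequences shows that $yX\in\St(\cP)$. So $\cP$ is resolving.

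Let $E$ be $K^{\oplus}$ or $\TC^{\oplus}$. Regularity gives $\St(\ho\cP)\simeq D^b(\cA)$, so $E(\ho\cP)\to E^S(\cA)$ is an equivalence by Propositions~\ref{prop:universal}(ii) and~\ref{prop:sphere}. Thus Proposition~\ref{prop:resolving} provides a cofiber sequence
\[
E(\ho\cP)\to E(\cP)\to E^S(\Perf(A)).
\]
The composite of its first map with $E(\cP)\to E(\ho\cP)$ is induced by the functor $\ho\cP\subset\cA\to\St(\cP)\to D^b(\cA)$. Using the cofiber sequence $P[-1]\to0\to P$, we see that this functor sends $h_P$ to a complex with homology $h_P$ in degree $0$ and $h_{P[-1]}=Th_P$ in degree $2$, naturally in $P$. By Proposition~\ref{prop:universal}(i) the composite is $1+T$, naturally in $E$. We obtain a map $E^S(\Perf(A))\to E(\ho\cP)/(1+T)$ with the same fiber as $E(\cP)\to E(\ho\cP)$. The trace map is an equivalence on these fibers by Proposition~\ref{prop:infinitesimal}.
\end{proof}

Theorem~\ref{thm:main} also applies to ring spectra whose homotopy groups are far from regular. For instance, if $p$ is large compared with $n$, then Patchkoria and Pstr\k{a}gowski~\cite{PP21} identify the triangulated category of $E(n)$-local spectra with Franke's derived category of periodic complexes of comodules. Hence the fiber of $K(L_n\bS)\to\TClog(L_n\bS)$ is equivalent to the fiber of the trace map for the compact objects of Franke's category.

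\begin{remark}\label{rem:sharp}
Three examples show that the main theorems cannot be simplified.

First, Theorem~\ref{thm:main} fails with ordinary $\TC$ in place of log $\TC$. The Morava $K$-theory spectrum $K(n)$ and the formal differential graded algebra $\bF_p[v_n^{\pm1}]$ have equivalent triangulated categories of perfect modules. The fiber of $K\to\TC$ has nonzero $T(n+1)$-localization for the former, because $K(K(n))$ does~\cite{AHW24} and $\TC(K(n))$ is $E(n)$-local. For the latter the fiber is a $K(\bF_p)$-module, and this localization vanishes.

Second, the fiber of $K(A)\to\TClog(A)$ is not determined by $\pi_*A$. Let $X$ be an elliptic curve over $\bF_5$ with origin $e$, and let $A$ be the derived endomorphism algebra of $\mathcal{O}_X\oplus\mathcal{O}_e$, so that $\Perf(A)\simeq\Perf(X)$. The graded ring $\pi_*A$ is independent of $X$~\cite{LP12}. Modulo $3$ the fiber is $K(A)/3$, and $\pi_0(K(A)/3)\cong(\bZ^2\oplus X(\bF_5))/3$ depends on $X$.

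Third, Schlichting's example shows that one has to invert $p$ in Theorem~\ref{thm:coeff}(ii). By Theorem~\ref{thm:main}, his two categories have trace maps with equivalent fibers, although their $K$-theory spectra differ.
\end{remark}

\end{document}
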